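\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Logarithmic Savings for $L^p$ Norms of Higher Rank Eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact quotient of an irreducible symmetric space of noncompact type and rank $r$. We show that joint eigenfunctions on $X$ with uniformly regular spectral parameter of size $t$ satisfy the local $L^p$ bound with a saving of $(\log t)^{-r/2}$, for every $p>2$. The saving is optimal for spectral windows of radius $1/\log t$. In compact type, we remove the logarithmic loss from Marshall's bound at the critical exponent. The proof uses $\ell^2$ decoupling, the geometry of maximal flats, and a bound for spherical functions at distances up to $\log t$.
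\end{abstract}

\maketitle

\section{Introduction}

Let $\psi$ be a Laplace eigenfunction with eigenvalue $t^2\ge 4$ on a compact Riemannian manifold of dimension $n$, normalised by $\|\psi\|_2=1$. For $1\le r<n$ put
\[
\sigma_r(p)=\begin{cases}\frac{n-r}{2}\big(\frac12-\frac1p\big), & 2\le p\le p_c,\\[2pt] \frac{n-r}{2}-\frac np, & p_c\le p\le\infty,\end{cases}
\qquad p_c=\frac{2(n+r)}{n-r}.
\]
Sogge \cite{So} proved that $\|\psi\|_p\ll t^{\sigma_1(p)}$, and this is attained on the sphere. If the curvature is negative, one may save a factor $(\log t)^{-1/2}$ for every $p>2$. This is due to B\'erard \cite{Be} for $p=\infty$ and to Hassell and Tacy \cite{HT} above the critical exponent. The remaining exponents were settled by Huang and Sogge \cite{HS}, after smaller savings had been found by Blair and Sogge \cite{BS1,BS2}. See \cite{Zh} for results on Laplace eigenfunctions under other geometric hypotheses.

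Now let $X$ be a compact quotient of an irreducible, non-Euclidean symmetric space $S$ of rank $r$, and let $\psi$ be an eigenfunction of all the invariant differential operators. Sarnak \cite{Sa} showed that $\|\psi\|_\infty\ll t^{\sigma_r(\infty)}$. When the direction of the spectral parameter stays away from the walls, Marshall \cite[Theorem 1.1]{Ma} proved that
\begin{equation}\label{marshall}
\|\psi\|_p\ll\begin{cases}(\log t)^{1/2}\,t^{\sigma_r(p)}, & p=p_c,\\ t^{\sigma_r(p)}, & p\ne p_c,\end{cases}
\end{equation}
and that the power of $t$ is attained in compact type. Two improvements are known in noncompact type. Harris, Hou and Huang \cite{HHH} removed the factor $(\log t)^{1/2}$, and Lutsko \cite{Lu} saved $(\log t)^{-r/2}$ at $p=\infty$. Interpolating these saves $(\log t)^{-\frac r2(1-p_c/p)}$ for $p>p_c$, and nothing for $p\le p_c$. Our main result gives the full saving for all $p>2$. From now on we write $\sigma=\sigma_r$.

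\begin{thm}\label{main}
Let $S=G/K$ be an irreducible non-Euclidean symmetric space of dimension $n$ and rank $r$, with $G$ connected, and let $X=\Gamma\backslash S$ be a compact manifold, where $\Gamma\subset G$ is discrete and acts freely. Let $\ga$ be a Cartan subspace and let $B^*\subset\ga^*$ be a compact set of regular elements. Suppose that $\psi$ is a joint eigenfunction on $X$ with $\|\psi\|_2=1$ and spectral parameter $t\lambda$, where $t\ge2$ and $\lambda\in B^*$. Let $2<p\le\infty$.
\begin{enumerate}
\item[(a)] If $S$ is of noncompact type, then
\[
\|\psi\|_p\ll_{X,B^*,p}(\log t)^{-r/2}\,t^{\sigma(p)}.
\]
\item[(b)] If $S$ is of compact type, then $\|\psi\|_p\ll_{X,B^*}t^{\sigma(p)}$, including at $p=p_c$.
\end{enumerate}
\end{thm}

Thus \eqref{marshall} is improved in every case in which it was not already sharp. For example, if $S=SL(3,\R)/SO(3)$ then $p_c=14/3$, and the bounds for $\|\psi\|_{14/3}$ given by \cite{Ma}, \cite{HHH} and Theorem \ref{main} are
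\[
t^{3/7}(\log t)^{1/2},\qquad t^{3/7},\qquad t^{3/7}(\log t)^{-1}
\]
respectively. We keep the regularity hypothesis of \cite{Ma,HHH,Lu}. We make no arithmetic assumption; for Hecke eigenfunctions, power savings at $p=\infty$ are known on many groups \cite{Ma2}.

Part (a) follows from a sharp bound for spectral projectors. Let $\Pi_{\nu,\varepsilon}$ be the orthogonal projection onto the span of the joint eigenfunctions that have a spectral parameter within distance $\varepsilon$ of $\nu$.

\begin{thm}\label{window}
With notation as in Theorem \ref{main}, let $S$ be of noncompact type and let $t$ be large. Uniformly for $1/\log t\le\varepsilon\le1$, we have
\[
\|\Pi_{t\lambda,\varepsilon}\|_{L^2(X)\to L^p(X)}\ll\varepsilon^{r/2}\,t^{\sigma(p)}.
\]
Conversely, there is $\nu\in\ga^*$ with $|\nu-t\lambda|\ll1$ such that $\|\Pi_{\nu,\varepsilon}\|_{L^2(X)\to L^p(X)}\gg\varepsilon^{r/2}t^{\sigma(p)}$.
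\end{thm}

The main difficulty lies in the range $p\le p_c$, where the local bound is attained by Gaussian beams along maximal flats. The kernel of a projector with $\varepsilon=1/L$ is a sum over exponentially many (in $L$) elements of $\Gamma$, and for such $p$ it cannot be estimated term by term. In negative curvature, \cite{BS1,BS2,HS} use microlocal cutoffs and bilinear oscillatory integral estimates to reduce to the lattice points near one geodesic, and then exploit the exponential decay of the kernel on the universal cover. We follow that strategy with flats in place of geodesics, but make the reduction in a different way. We decompose the input function in physical space, and apply the decoupling theorem of Bourgain and Demeter \cite{BD} for the sphere on balls not much larger than a wavelength. No restriction or decoupling estimate for the higher codimension orbits of $K$ is needed in this step.

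\subsection{Spherical functions at large distances}

Let $S$ be of noncompact type. Let $\Sigma^+$ be the set of positive restricted roots, $m_\alpha$ their multiplicities, $\ga^+$ the closed positive chamber, and $W$ the Weyl group. For $t\ge2$, $H\in\ga^+$ and $\nu\in\ga^*_\C$, define
\[
\Theta(H)=\prod_{\alpha\in\Sigma^+}(1+t\sinh\alpha(H))^{-m_\alpha/2},\qquad s(H)=\min_{\alpha\in\Sigma^+}|\alpha(H)|,
\]
\[
Q(\nu)=\max\Big\{1,\ |\nu|/t,\ \max_{\alpha\in\Sigma^+}t/|\langle\nu,\alpha\rangle|\Big\}.
\]

\begin{thm}\label{phithm}
For regular $\nu\in\ga^*$, the spherical function $\varphi_\nu$ may be written as
\[
\varphi_\nu(\exp H)=\sum_{w\in W}e^{iw\nu(H)}a_w(H)
\]
with $a_w$ smooth, where for $H\in\ga^+$ and $|H|\le\log t$ we have
\[
|a_w(H)|\ll Q(\nu)^C\,\Theta(H),\qquad|\nabla a_w(H)|\ll Q(\nu)^C\,(1+s(H)^{-1})\,\Theta(H).
\]
Here $C$ and the implied constants depend only on $S$.
\end{thm}

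When $H$ and $Q(\nu)$ are bounded, the resulting bound for $\varphi_\nu$ is \cite[Theorem 1.3]{Ma}. Lutsko \cite{Lu} extended it to growing $H$ with a loss of $e^{C|H|}$, and bounds with exponential decay in $H$ are studied in \cite{BMMP}. We need the correct decay in $t$ and $H$ simultaneously. We obtain it from a first order differential system, a method used for the rational Dunkl kernel by R\"osler and de Jeu \cite{RJ}; see \cite{La,CLWW} for recent uniform bounds in that setting.

Theorem \ref{window} is proved in \S\ref{Lp}, assuming Theorem \ref{phithm} and Proposition \ref{key}. These two results are proved in \S\ref{phibounds} and \S\ref{flats} respectively. Compact type is treated in \S\ref{compact}.

\section{Bounds for spectral projectors in noncompact type}\label{Lp}

\subsection{Notation}

We may assume that $G$ is semisimple with finite center. Let $\gk+\p$ be the Cartan decomposition of its Lie algebra, $o\in S$ the base point, $A(x)\in\ga$ the Iwasawa projection for $G=NAK$, and $\rho=\frac12\sum m_\alpha\alpha$. Put $d=n-r=\sum m_\alpha$. We assume throughout that $t$ is large. Implied constants may depend on $X$, $B^*$ and $p$.

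For $x,y\in S$, let $H(y,x)\in\ga^+$ be the Cartan projection of $y^{-1}x$. It is $G$-invariant, has length $\dist(y,x)$, and is $1$-Lipschitz in each variable \cite[Lemma 2.3]{Ka}. We call $K$-biinvariant functions radial, and write $u(H)$ for $u(\exp H)$. A compactly supported radial function acts on functions on $S$ or $X$ by
\[
f*u(x)=\int_Sf(y)\,u(H(y,x))\,dy.
\]
These operators commute, and the adjoint is given by $u^*(g)=\overline{u(g^{-1})}$. If $u$ is supported in $|H|\le R$, counting lattice points shows that its $L^1(X)\to L^\infty(X)$ norm is $\ll e^{CR}\|u\|_\infty$.

We use the following facts from \cite[Ch.~I and IV]{He1}. Up to a constant, the radial part of the volume form is $J(H)\,dH$, where $J=\prod(\sinh\alpha)^{m_\alpha}$. Note that
\begin{equation}\label{ThetaJ}
t^d\,\Theta^2J\le1.
\end{equation}
An eigenfunction has parameter $\nu$ if it has the same eigenvalues as $\varphi_\nu$, and then $u$ acts on it by the scalar $\widehat u(\nu)=\int_Su\varphi_{-\nu}$. The inversion and Plancherel formulas hold with respect to a measure $|\mathbf c(\nu)|^{-2}d\nu$ on $\ga^*$, whose density is $\ll(1+|\nu|)^d$, and is $\asymp t^d$ when $Q(\nu)\ll1$. Let $\cS$ be the union of $\ga^*$ and the set of parameters occurring in $L^2(X)$. If $\nu\in\cS$ then $|\varphi_{\pm\nu}|\le1$ and $|\operatorname{Im}\nu|\le|\rho|$, and either $\nu$ is real or $\operatorname{Re}\nu$ is singular.

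Fix $Q_0$ so that $Q(\nu)\le Q_0$ for all real $\nu$ within distance $t^{1/2}$ of $tWB^*$. We call $\nu$ \emph{admissible} if it is real and $Q(\nu)\le Q_0$.

We use the Marcinkiewicz theorem in the following form \cite[Theorem 1.4.19]{Gr}. Suppose that for $i=0,1$ we have $|\langle Tf,g\rangle|\le C_i|E_1|^{x_i}|E_2|^{y_i}$ whenever $|f|\le1_{E_1}$ and $|g|\le1_{E_2}$, where $x_i,y_i\in(0,1)$, $x_0\ne x_1$ and $y_0\ne y_1$. If $p\ge2$ and $(1/p',1/p')=(1-\vartheta)(x_0,y_0)+\vartheta(x_1,y_1)$ with $0<\vartheta<1$, then $\|T\|_{p'\to p}\ll C_0^{1-\vartheta}C_1^\vartheta$.

\subsection{Plan of the proof}

By a $TT^*$ argument, we must bound the $L^{p'}\to L^p$ norm of the kernel $t^d\varphi_\nu$, truncated at distance $c_0\log t$, by $t^{2\sigma(p)}$. We divide the kernel into shells $|H|\approx j$, and show that their norms decay exponentially in $j$. On each shell, the part near the walls has small $L^2\to L^2$ norm. The remaining part has size about $t^{d/2}e^{-\rho(H)}$ on $S$. Proposition \ref{key} shows that passing to $X$ effectively multiplies this size by $j^r$, rather than by the number of lattice points in the shell.

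\subsection{A frequency cutoff}

We first remove the singular and nontempered parts of the spectrum.

\begin{lem}\label{chi}
There is a smooth radial function $\chi=\chi^*$, supported in $|H|\le1/t$ and with $\|\chi\|_1\ll1$, such that $\widehat\chi\ge0$ on $\cS$, $\widehat\chi(\nu)\gg1$ for admissible $\nu$, and
\begin{equation}\label{chibound}
\widehat\chi(\nu)\,|\varphi_{\pm\nu}(H)|\ll\Theta(H)\qquad(\nu\in\cS,\ |H|\le\log t).
\end{equation}
\end{lem}

\begin{proof}
Let $b\ge0$ be a radial function of integral $1$, obtained by rescaling a fixed bump function of $\dist(o,x)$ to radius $c/t$. For real $\nu$ and $x$ near $o$ we have $\varphi_\nu(x)=1+O((1+|\nu|)\dist(o,x))$. Hence $|\widehat b(\nu)|\ge1/2$ for admissible $\nu$ if $c$ is small. Applying powers of the Laplacian shows that $\widehat b(\nu)\ll_m(1+|\nu|/t)^{-m}$ on $\cS$ for every $m$.

Let $n_0$ be a large even integer, and let $D$ be the invariant differential operator with eigenvalue $\prod_{\alpha\in\Sigma^+}\langle\nu,\alpha\rangle^{n_0}$. It has order $n_0|\Sigma^+|$, so $\chi_0=t^{-n_0|\Sigma^+|}Db$ has $\|\chi_0\|_1\ll1$. Moreover $\widehat\chi_0(\nu)\ll Q(\nu)^{-n_0}$ on $\cS$, and $|\widehat\chi_0(\nu)|\gg1$ for admissible $\nu$. Take $\chi=\chi_0*\chi_0^*$, so that $\widehat\chi=|\widehat\chi_0|^2$ on $\cS$. For real $\nu$, \eqref{chibound} follows from Theorem \ref{phithm}. For nonreal $\nu\in\cS$ we have $Q(\nu)\gg t$, and it follows from $|\varphi_{\pm\nu}|\le1$ and $\Theta(H)\ge t^{-C}$.
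\end{proof}

We write $T_uf=f*\chi*u$. We call a measurable radial function $u$ \emph{dominated} if it is supported in $|H|\le\log t$ and satisfies $|u|\ll t^d\Theta$. Let $V(u)$ be the Lebesgue measure of $\{H\in\ga^+:u(H)\ne0\}$.

\begin{lem}\label{L2}
Let $u$ be dominated. The following hold on both $S$ and $X$.
\begin{enumerate}
\item[(a)] $\|T_u\|_{2\to2}\ll V(u)$.
\item[(b)] $T_u^*T_u=T_{\widetilde u}$, where $\widetilde u=\chi*u*u^*$ satisfies $|\widetilde u(H)|\ll V(u)\,t^d\,\Theta(H)$ for $|H|\le\log t$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{chibound} and \eqref{ThetaJ}, we have $|\widehat\chi(\nu)\widehat u(\nu)|\ll\int|u|\Theta J\,dH\ll V(u)$ on $\cS$, which gives (a). For (b), inversion and the Plancherel formula give
\[
|\widetilde u(H)|\le\int\widehat\chi(\nu)|\widehat u(\nu)|^2|\varphi_\nu(H)||\mathbf c(\nu)|^{-2}d\nu\ll\Theta(H)\|u\|_2^2,
\]
and $\|u\|_2^2\ll t^dV(u)$ by \eqref{ThetaJ}.
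\end{proof}

\subsection{Bounds for kernels near the origin}

We shall cut kernels along the level sets of $J$; a decomposition by the size of the Weyl discriminant is also used in \cite{HHH}. The volume estimates we need go back to Clerc \cite[\S6]{Cl}. Put $\beta_0=2r/d$, so that $p_c=2(1+\beta_0)$.

\begin{lem}\label{sublevel}
There are $\beta>\beta_0$ and $c>0$ such that for all $\tau>0$ and $j\ge2$,
\begin{align}
|\{H\in\ga^+:J(H)^{-1/2}\ge\tau\}|&\ll\tau^{-\beta_0},\label{sub1}\\
|\{H\in\ga^+:J(H)^{-1/2}\ge\tau,\ j-1\le|H|\le j+1\}|&\ll e^{-cj}\tau^{-\beta}.\label{sub2}
\end{align}
\end{lem}

\begin{proof}
Order the simple roots arbitrarily as $x_1,\dots,x_r$, and let $d_i$ be the total multiplicity of the positive roots in the span of $x_1,\dots,x_i$. The quadratic form $\sum m_\alpha\langle\alpha,\cdot\rangle^2/|\alpha|^2$ is $W$-invariant with trace $d$, so by irreducibility it equals $(d/r)|\cdot|^2$. Taking its trace on the span of $x_1,\dots,x_i$ gives $id/r>d_i$ for $0<i<r$. The inequality is strict because the Dynkin diagram is connected. Choose $\beta>\beta_0$ so that $\beta d_i/2<i$ for all orderings and all $0<i<r$.

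Let $J_0=\prod\alpha^{m_\alpha}$. On the cone $0\le x_1\le\dots\le x_r$ we have $J_0\asymp\prod x_i^{d_i-d_{i-1}}$. Integrating in $x_1,\dots,x_{r-1}$ in turn shows that $J_0^{-\beta/2}$ is integrable over the unit sphere in $\ga^+$. Since $J\ge J_0$ and $J_0$ is homogeneous of degree $d$, polar coordinates give \eqref{sub1}. For $|H|\ge1$ we have $J(H)\gg e^{2\rho(H)}J_0(H/|H|)$ and $\rho(H)\gg|H|$. The integral of $J^{-\beta/2}$ over the $j$th shell is therefore $\ll e^{-cj}$, which gives \eqref{sub2}.
\end{proof}

The next proposition recovers the endpoint bound of \cite{HHH}. We give a different proof, which also applies in compact type. It follows the interpolation argument of Bourgain \cite{Bo} and Bak and Seeger \cite{BaS}.

\begin{prop}\label{local}
If $u$ is dominated and supported in $|H|\le2$, then $\|T_u\|_{p'\to p}\ll t^{2\sigma(p)}$ on $X$ for $2\le p\le\infty$.
\end{prop}

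\begin{proof}
The case $p=2$ is Lemma \ref{L2}, and the case $p=\infty$ follows from $|u|\ll t^d$. By the Riesz--Thorin theorem we may assume that $p=p_c$. Let
\begin{equation}\label{test}
|f|\le1_{E_1},\qquad|g|\le1_{E_2},\qquad|E_i|=v_i\,t^{-d/2}.
\end{equation}
Let $u'$ be the restriction of $u$ to $\{J^{-1/2}\ge\tau\}$. Then $V(u')\ll\tau^{-\beta_0}$ by \eqref{sub1}, and $|u-u'|\ll\tau t^{d/2}$ by \eqref{ThetaJ}. Hence
\[
t^{d/2}|\langle T_uf,g\rangle|\ll\tau v_1v_2+\tau^{-\beta_0}(v_1v_2)^{1/2}.
\]
Choosing $\tau$ to balance the terms gives
\begin{equation}\label{rwt}
t^{d/2}|\langle T_uf,g\rangle|\ll(v_1v_2)^{1/p'}.
\end{equation}
This argument applies equally to dominated functions supported in $|H|\le5$. By Lemma \ref{L2}(b), we may therefore apply \eqref{rwt} to the kernel of $T_{u'}^*T_{u'}$, and obtain $t^{d/2}\|T_{u'}f\|_2^2\ll\tau^{-\beta_0}v_1^{2/p'}$ for every $\tau$. It follows that
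\[
t^{d/2}|\langle T_uf,g\rangle|\ll\tau v_1v_2+\tau^{-\beta_0/2}v_1^{1/p'}v_2^{1/2}.
\]
Balancing again, and using $1+\beta_0/2=(p+2)/4$, we find
\[
|\langle T_uf,g\rangle|\ll t^{2\sigma(p)}|E_1|^{1/p'+\kappa_0}|E_2|^{1/p'-\kappa_0},\qquad\kappa_0=\frac{p-2}{p(p+2)}>0.
\]
Replacing $u$ by $u^*$ gives the same bound with $-\kappa_0$ in place of $\kappa_0$. The Marcinkiewicz theorem completes the proof.
\end{proof}

\subsection{Bounds for kernels on distant shells}

The following result, proved in \S\ref{flats}, is the main new ingredient.

\begin{prop}\label{key}
There are $\theta,\eta\in(0,1)$ such that the following holds with $\Lambda=t^\theta$. Let $\nu$ be admissible and $1\le R\le\log\Lambda$. Let $\omega:\ga^+\to[0,1]$ be $\Lambda$-Lipschitz and supported in $\{|H|\le R,\ s(H)\ge1/\Lambda\}$, and put $u=t^d\omega\varphi_\nu$. For every $f\in L^2(X)$ we may write $T_uf=g_\infty+g_2$, where
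\[
\|g_\infty\|_\infty\ll\big(R^r\|u\|_\infty+t^{d/2-\eta}\big)\|f\|_1,\qquad\|g_2\|_2\ll t^{-\eta}\|f\|_2.
\]
\end{prop}

Let $\zeta_j(H)=\max\{0,1-\big||H|-j\big|\}$. For admissible $\nu$, put $u_j=t^d\zeta_j\varphi_\nu$. By Theorem \ref{phithm}, $u_j$ is dominated if $j+1\le\log t$.

\begin{prop}\label{shell}
There is $c_0\in(0,1/2)$, and for each $2<p\le\infty$ a constant $c(p)>0$, such that on $X$ we have
\[
\|T_{u_j}\|_{p'\to p}\ll e^{-c(p)j}\,t^{2\sigma(p)}\qquad(2\le j\le c_0\log t).
\]
\end{prop}

\begin{proof}
Let $\beta$ and $c$ be as in Lemma \ref{sublevel}, and put $\kappa_1=\beta/(1+\beta)$. Since $1-2/p_c=\beta_0/(1+\beta_0)$, we may fix $p_1>p_c$ with $\kappa:=1-2/p_1<\kappa_1$. Let $f$ and $g$ be as in \eqref{test}, and put
\[
v=(v_1v_2)^{1/2},\qquad I=v^{-1}t^{d/2}|\langle T_{u_j}f,g\rangle|.
\]
We claim that for some $c'>0$,
\begin{equation}\label{claim}
I\ll e^{-c'j}v^\kappa.
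\end{equation}
For $\tau>0$, define
\[
\omega=\zeta_j\cdot\min\{1,\max\{0,\tau J^{1/2}-1\}\},\qquad u=t^d\omega\varphi_\nu.
\]
Then $\|u\|_\infty\ll\tau t^{d/2}$ by \eqref{ThetaJ}, and $\|T_{u_j-u}\|_{2\to2}\ll e^{-cj}\tau^{-\beta}$ by Lemma \ref{L2} and \eqref{sub2}. We consider three ranges of $v$.

\emph{Small $v$.} The trivial $L^1\to L^\infty$ bound for $T_u$ gives $I\ll e^{Cj}\tau v+\tau^{-\beta}$. With $\tau=v^{-1/(1+\beta)}$ this becomes $I\ll e^{Cj}v^{\kappa_1}$. This proves \eqref{claim} for $v\le e^{-C_1j}$, where $C_1=(C+1)/(\kappa_1-\kappa)$.

\emph{Large $v$.} Lemma \ref{L2} gives $I\ll V(u_j)\ll j^r$. This proves \eqref{claim} for $v\ge e^{c_1j}$, where $c_1=c/(2+2\beta)$.

\emph{Intermediate $v$.} Suppose that $e^{-C_1j}\le v\le e^{c_1j}$, and take $\tau=(e^{cj}v)^{-1/(1+\beta)}\le e^{C_1j}$. On the support of $\omega$ we have $\tau^{-2}\le J(H)\le e^{Cj}s(H)$. Moreover $|\nabla\log J|\ll1+s(H)^{-1}$. Hence there is $C_2$ such that $\omega$ is supported in $s(H)\ge e^{-C_2j}$ and is $e^{C_2j}$-Lipschitz. If $c_0$ is small, Proposition \ref{key} applies with $R=j+1$ and gives
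\[
I\ll j^r\tau v+e^{-cj}\tau^{-\beta}+t^{-\eta}(1+v)\ll j^re^{-2c_1j}v^{\kappa_1}+t^{-\eta}(1+v).
\]
The first term is at most $j^re^{-c_1j}v^\kappa$. The second is $\ll e^{-j}v^\kappa$ if $c_0$ is small. This proves \eqref{claim}.

The claim says that $|\langle T_{u_j}f,g\rangle|\ll e^{-c'j}t^{\frac d2(1-2/p_1)}(|E_1||E_2|)^{1/p_1'}$. Marcinkiewicz interpolation with $\|T_{u_j}\|_{2\to2}\ll j^r$ gives the proposition for $2<p\le p_c$. On the support of $u_j$ some root is $\gg1$, so $\|u_j\|_\infty\ll t^{d-1/2}$. Thus $\|T_{u_j}\|_{1\to\infty}\ll e^{Cj}t^{d-1/2}\le e^{-j}t^d$ if $c_0$ is small. This is the case $p=\infty$, and the Riesz--Thorin theorem gives the remaining cases.
\end{proof}

\subsection{Summation over shells}\label{sum}

We now prove the upper bound in Theorem \ref{window}. Let $h\ge0$ be a function on $\ga^*$ that is at least $1$ on the unit ball, and whose Fourier transform is smooth and supported in $|H|\le1/2$. Let $L=\lfloor\min\{1/\varepsilon,c_0\log t\}\rfloor$, so that $L\asymp1/\varepsilon$, and put
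\[
h_L(\nu)=\sum_{w\in W}h(L(w\nu-t\lambda)).
\]
By the Paley--Wiener theorem \cite[Ch.~IV, Theorem 7.1]{He1}, $h_L$ is the transform of a smooth radial function $k_0$ supported in $|H|\le L/2$. Let $k=k_0*k_0^*$. On $\cS$ we have $\widehat\chi\,\widehat k=\widehat\chi\,|h_L|^2\ge0$. Any element of $\cS$ within $\varepsilon$ of $t\lambda$ has regular real part, so it is real, and $\widehat\chi\,\widehat k\gg1$ there. Therefore
\begin{equation}\label{TT}
\|\Pi_{t\lambda,\varepsilon}f\|_2^2\ll\langle T_kf,f\rangle\le\|T_k\|_{p'\to p}\|f\|_{p'}^2.
\end{equation}
Since $\zeta_0+\dots+\zeta_L=1$ on the support of $k$, inversion gives
\[
k=\int_{\ga^*}h_L(\nu)^2\sum_{j=0}^L\zeta_j\varphi_\nu\,|\mathbf c(\nu)|^{-2}d\nu.
\]
The inadmissible $\nu$ contribute a function of size $O(t^{-\infty})$ supported in $|H|\le\log t$, which is negligible. For admissible $\nu$ we apply Proposition \ref{local} to $u_0+u_1$, and Proposition \ref{shell} to the other terms. We obtain
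\[
\|T_k\|_{p'\to p}\ll t^{2\sigma(p)}\Big(1+\sum_{j\ge2}e^{-c(p)j}\Big)\int h_L(\nu)^2d\nu+O(t^{-\infty})\ll L^{-r}t^{2\sigma(p)}.
\]
The upper bound follows from \eqref{TT} by duality. Taking $\varepsilon=1/\log t$ gives Theorem \ref{main}(a), the case of bounded $t$ being trivial.

\subsection{Sharpness of Theorem \ref{window}}

We use the two wave packets described in \cite{Ma}; see also \cite{HHH}. Define $k$ as in \S\ref{sum}, but with $L$ a small positive constant. If $f$ is supported near $o$, then $\langle f*k,f\rangle$ has the same value on $X$ as on $S$. By the Plancherel theorem on $S$ \cite[Ch.~III, \S1]{He2},
\[
\langle f*k,f\rangle\gg t^d\int_{|\nu-t\lambda|\le1}\int_K\Big|\int_Sf(x)e^{(\rho-i\nu)(A(lx))}dx\Big|^2dl\,d\nu.
\]
Take $f(x)=1_E(x)e^{it\lambda(A(x))}$, with $E$ chosen as follows in terms of a small constant $c>0$.

If $p\ge p_c$, let $E$ be the ball of radius $c/t$ about $o$. The inner integral then has modulus $\gg|E|$ for all $l$.

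If $p<p_c$, let $E$ be the set of points $\exp(Z)o$ with $Z\in\p$, $|Z|\le c$ and $\dist(Z,\ga)\le ct^{-1/2}$, so that $|E|\asymp t^{-d/2}$. For $Y\in\gk$, the function $A(\exp(Y)x)-A(x)$ vanishes at $Y=0$. Its $Y$-derivative there also vanishes if $x=\exp(H)o$ with $H\in\ga$, because $\Ad(\exp(-H))Y$ has no $\ga$-component in the Iwasawa decomposition. This function is therefore $O(c^2/t)$ for $x\in E$ and $|Y|\le ct^{-1/2}$. Since $A$ is left invariant under the centraliser $M$ of $\ga$ in $K$, and $\dim K/M=d$, the inner integral has modulus $\gg|E|$ on a set of $l$ of measure $\gg t^{-d/2}$.

In both cases $\langle f*k,f\rangle\gg t^{2\sigma(p)}\|f\|_{p'}^2$. Expand the left side in eigenfunctions on $X$. The parameters at distance more than $t^{1/2}$ from $Wt\lambda$ are negligible. By the decay of $h$ and the upper bound with $\varepsilon=1$ (for a slightly larger $B^*$), those at distance between $C$ and $t^{1/2}$ contribute $O(C^{-1}t^{2\sigma(p)}\|f\|_{p'}^2)$. Fix $C$ large. The remaining parameters are covered by $O(\varepsilon^{-r})$ balls of radius $\varepsilon$ with real centers. For one of these we have $\|\Pi_{\nu,\varepsilon}f\|_2^2\gg\varepsilon^rt^{2\sigma(p)}\|f\|_{p'}^2$, as required.

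\section{Concentration near maximal flat subspaces}\label{flats}

We now prove Proposition \ref{key}, and keep its notation. A flat will mean a maximal flat in $S$, and $\cN_\delta(F)$ will denote the $\delta$-neighbourhood of $F$. We use the parameters
\[
P=t^{1/(30n)},\qquad\delta=P^{-1/2},\qquad\delta_1=P^{-1/4},\qquad\mu_1=P^{-1/8},\qquad\mu_2=\mu_1^{1/(8n)},
\]
and define $\eta$ by $t^{-2\eta}=\mu_2^{1/(2n)}$. Constants $C$ in this section do not depend on $\theta$. We choose $\theta$ last, so that each factor $\Lambda^C$ is smaller than any power of $t$ with which it is compared.

\subsection{Intersections of flats}

We extend $s$ to a $G$-invariant function on tangent vectors.

\begin{lem}\label{geometry}
Let $F$ and $F'$ be flats, and let $R_1\ge1$.
\begin{enumerate}
\item[(a)] Suppose that $z\in F\cap F'$, that $\xi\in T_zF$ is regular, and that $\xi'\in T_zF'$. If $x\in F'$ and $\dist(x,z)\le R_1$, then $\dist(x,F)\le e^{CR_1}|\xi-\xi'|/s(\xi)$.
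\item[(b)] Suppose that a ball of radius $R_1$ contains a point $x\in F'$ with $\dist(x,F)\ge1$, and points $y_1,y_2\in\cN_\varrho(F)\cap\cN_\varrho(F')$. Then $s(H(y_1,y_2))\le e^{CR_1}\varrho$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), take $z=o$ and $T_zF=\ga$, and write $x=\exp(Z)o$ with $Z\in T_zF'$. Since $[\xi',Z]=0$, we have
\[
s(\xi)\dist(Z,\ga)\le|[\xi,Z]|=|[\xi-\xi',Z]|\ll R_1|\xi-\xi'|.
\]
The exponential map is $e^{CR_1}$-Lipschitz on the ball of radius $R_1$, so (a) follows.

For (b), we may assume that $\varrho\le e^{-C'R_1}$ with $C'$ large, as otherwise the claim is trivial. Take $y_1=o$. Each of the flats may be moved to pass through $o$ by an isometry $\exp(Z)$ with $Z\in\p$ and $|Z|\le\varrho$. This isometry moves a point $go$ by at most $|\Ad(g^{-1})Z|$, which is at most $e^{CR_1}\varrho$ for the points in question. After replacing $\varrho$ by $e^{CR_1}\varrho$, we may thus assume that $o\in F\cap F'$ and $\dist(x,F)\ge1/2$.

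Choose $\xi\in T_oF$ and $\xi'\in T_oF'$ whose exponentials lie within $\varrho$ of $y_2$. Nonpositive curvature gives $|\xi-\xi'|\le2\varrho$, so (a) gives $s(\xi)\le e^{CR_1}\varrho$. Finally, $s(H(y_1,y_2))=s(\xi)+O(\varrho)$.
\end{proof}

\subsection{Plane waves and decoupling}

On a very small ball, each translate of $u$ is a sum of plane waves whose directions lie in one flat.

\begin{lem}\label{plane}
For $y,z\in S$ and $Z\in T_zS$ with $|Z|\le P^3$, we have
\[
u\big(H(y,\exp_z(Z/|\nu|))\big)=\sum_{w\in W}c_w(y,z)e^{i\langle\xi_w(y,z),Z\rangle}+O(t^{d/2-3/4}).
\]
The sum is omitted if $\omega(H(y,z))=0$. Otherwise $|c_w|\ll\Lambda^Ct^{d/2}$, and the $\xi_w\in T_zS$ are unit vectors with $s(\xi_w)\gg1$, tangent to the unique flat through $y$ and $z$. Both depend continuously on $y$.
\end{lem}

\begin{proof}
Put $Z'=Z/|\nu|$, so that $|Z'|\ll t^{-19/20}$. Put $H=H(y,z)$ and $H'=H(y,\exp_zZ')$, so that $|H'-H|\le|Z'|$. By Theorem \ref{phithm}, the functions $t^d\omega a_w$ have supremum and Lipschitz constant $\ll\Lambda^Ct^{d/2}$. Hence
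\begin{equation}\label{freeze}
u(H')=\sum_wt^d\omega(H)a_w(H)e^{iw\nu(H')}+O(\Lambda^Ct^{d/2-19/20}).
\end{equation}
We may now assume that $\omega(H)\ne0$, so that $s(H)\ge1/\Lambda$. Take $y=o$ and $z=\exp(H)o$, and identify $T_zS$ with $\p$ by means of $\exp(H)$. Write $Z'=Z_1+Z_2$ with $Z_1\in\ga$ and $Z_2\perp\ga$.

Choose $Y\in\gk$, orthogonal to the centraliser of $\ga$, with $-\sinh(\ad H)Y=Z_2$. The vector $Y'=e^{-\ad H}Y$ has $\p$-component $Z_2$. Its $\gk$-component $\cosh(\ad H)Y$ has length at most $\coth(s(H))|Z_2|\ll\Lambda|Z'|$. By Taylor's theorem at $o$, the point
\[
\exp(Y)\exp(H+Z_1)o=\exp(H)\exp(Y')\exp(Z_1)o
\]
lies within $O(\Lambda^2|Z'|^2)$ of $\exp(H)\exp(Z')o=\exp_zZ'$. Therefore $H'=H+Z_1+O(\Lambda^2|Z'|^2)$. Identifying $\ga^*$ with $\ga$, we obtain
\[
w\nu(H')=w\nu(H)+\langle w\nu/|\nu|,Z\rangle+O(\Lambda^2t^{-9/10}).
\]
Substituting this into \eqref{freeze} proves the lemma, with $\xi_w=w\nu/|\nu|$.
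\end{proof}

\begin{lem}\label{decoupling}
Let $q=2(n+1)/(n-1)$. Let $U$ be a Schwartz function on $\R^n$ whose Fourier transform is supported in $\big||\xi|-1\big|\le P^{-2}$. Suppose that $\int|\widehat U|\le\cM$, and that the integral of $|\widehat U|$ over every ball of radius $1/P$ is at most $\mu\cM$. Then for every $\iota>0$,
\[
\|U\|_q^q\ll_\iota P^\iota(\mu\cM^2)^{2/(n-1)}\|U\|_2^2.
\]
\end{lem}

\begin{proof}
Partition the shell into caps of diameter $\asymp1/P$, and let $U_i$ be the Fourier projections of $U$ to these caps. The decoupling theorem \cite[Theorem 1.1]{BD} states that $\|U\|_q\ll_\iota P^\iota(\sum\|U_i\|_q^2)^{1/2}$ for every $\iota>0$. By H\"older's inequality,
\[
\sum\|U_i\|_q^2\le\Big(\sum\|U_i\|_2^2\Big)^{2/q}\Big(\sum\|U_i\|_\infty^2\Big)^{1-2/q}.
\]
The first sum on the right is $\|U\|_2^2$, and the second is $\ll\sum\|\widehat U_i\|_1^2\ll\mu\cM^2$. Since $q/2-1=2/(n-1)$, the lemma follows.
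\end{proof}

We deduce that, up to a small error in $L^2$, the function $T_uf$ can be large only near flats that carry much of the mass of $f$.

\begin{lem}\label{spread}
Let $\mu\in\{\mu_1,\mu_2\}$. Let $f\in L^2(S)$ satisfy $\|f\|_1\le1$, and let $\phi=T_uf$ on $S$. Let $\Omega\subset S$ be a Borel set, and suppose that
\[
\int_{\cN_{2\delta}(F)}|f|\le\mu\quad\text{for every flat $F$ with }\dist(F,\Omega)\le1.
\]
If $\Omega'=\{x\in\Omega:|\phi(x)|>\mu^{1/4}t^{d/2}\}$, then $\int_{\Omega'}|\phi|^2\ll\mu^{1/n}\|\phi\|_2^2$.
\end{lem}

\begin{proof}
Let $\varrho=P^2/|\nu|$, and let $z$ be a point such that the ball $B(z,\varrho)$ meets $\Omega'$. Put $\phi_z(Z)=\phi(\exp_z(Z/|\nu|))$. Integrating Lemma \ref{plane} against $f*\chi$ gives
\begin{equation}\label{approx}
\phi_z(Z)=\int e^{i\langle\xi,Z\rangle}d\mathfrak m(\xi)+O(t^{d/2-3/4})\qquad(|Z|\le P^3).
\end{equation}
Here $\mathfrak m$ is the measure on the unit sphere of $T_zS$ obtained by pushing forward $(f*\chi)(y)c_w(y,z)\,dy$ under $y\mapsto\xi_w(y,z)$ and summing over $w$. Its total variation is $\ll\Lambda^Ct^{d/2}$.

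Consider a ball of radius $2/P$ in $T_zS$ that contains some $\xi_{w_0}(y_0,z)$, and let $F$ be the flat through $y_0$ and $z$. If $\xi_w(y,z)$ lies in the same ball, then Lemma \ref{geometry}(a) and $\dist(y,z)\le R\le\log\Lambda$ give $\dist(y,F)\ll\Lambda^C/P$. Thus $y\in\cN_\delta(F)$. Since $z\in F$, our hypothesis applies to $F$. The $|\mathfrak m|$-measure of the ball is therefore
\[
\ll\Lambda^Ct^{d/2}\int_{\cN_\delta(F)}|f*\chi|\ll\Lambda^Ct^{d/2}\mu.
\]

Fix a rotation invariant Schwartz function $b$ on $\R^n$ with $|b|\ge1$ on the unit ball and with Fourier support in the unit ball. We have shown that
\[
U(Z)=b(Z/P^2)\int e^{i\langle\xi,Z\rangle}d\mathfrak m(\xi)
\]
satisfies the hypotheses of Lemma \ref{decoupling} with $\cM\ll\Lambda^Ct^{d/2}$. Let $\Omega_z$ be the nonempty set of $Z$ with $|Z|\le P^2$ that correspond to points of $\Omega'$. Since $\mu\ge1/t$, \eqref{approx} gives $|U|\ge\frac12|\phi_z|\ge\frac12\mu^{1/4}t^{d/2}$ on $\Omega_z$. If $\iota$ and $\theta$ are small, it follows that
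\begin{equation}\label{oneball}
\int_{\Omega_z}|\phi_z|^2\ll(\mu^{1/2}t^d)^{-2/(n-1)}\|U\|_q^q\ll P^\iota\Lambda^C\mu^{1/(n-1)}\|U\|_2^2\ll\mu^{1/n}\|U\|_2^2.
\end{equation}

By \eqref{approx} and the decay of $b$,
\[
\|U\|_2^2\ll\int_{|Z|\le P^3}|b(Z/P^2)\phi_z(Z)|^2dZ+P^{2n}t^{d-3/2}.
\]
Since $\widehat U$ has bounded support, $\|U\|_2^2\gg\|U\|_\infty^2\gg t^{d-1/2}$. As $P^{2n}=t^{1/15}$, the last term may be absorbed into the left side. Combining this with \eqref{oneball} and returning to $S$, we find
\[
\int_{\Omega'\cap B(z,\varrho)}|\phi|^2\ll\mu^{1/n}\int_{B(z,P\varrho)}|\phi(x)|^2\big(1+\dist(x,z)/\varrho\big)^{-n-1}dx.
\]
This also holds when $B(z,\varrho)$ does not meet $\Omega'$. Integrating over $z\in S$ and dividing by $\varrho^n$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Let $\cD\subset S$ be a bounded Borel fundamental domain. Regard $f$ as a function on $S$ supported in $\cD$, and assume that $\|f\|_1=1$. We apply $T_u$ on $S$; the required function on $X$ is then the periodisation $\sum_{\gamma\in\Gamma}T_uf(\gamma x)$.

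All the functions below are supported in a ball $\cB\supset\cD$ of radius $R+O(1)$. We call such a function \emph{negligible} if it is the sum of a function with $L^\infty$ norm $\ll t^{d/2-2\eta}$ and a function with $L^2$ norm $\ll R^rt^{-2\eta}\|f\|_2$. An orbit of $\Gamma$ has $O(\Lambda^C)$ points in $\cB$, so the periodisation of a negligible function satisfies the bounds of the proposition. Note that $u$ is dominated and $V(u)\ll R^r$, so that $\|T_u\|_{2\to2}\ll R^r$.

\emph{Step 1: removing thin sets.} Call a Borel set $E\subset\cD$ \emph{thin} if $s(H(y_1,y_2))\le\delta_1$ for all $y_1,y_2\in E$. Let $E$ be thin, and put $f_E=f1_E$. In the identity
\[
\|T_uf_E\|_2^2=\langle(f_E*\chi)*\widetilde u,f_E\rangle,
\]
the function $\widetilde u$ is evaluated only where $s(H)\le2\delta_1$ and $|H|\ll1$. This set of $H$ has measure $O(\delta_1)$. Restricting $\widetilde u$ to it and applying both parts of Lemma \ref{L2}, we obtain
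\[
\|T_uf_E\|_2^2\ll R^r\delta_1\|f_E\|_2^2.
\]

If some thin set carries more than $\mu_1$ of the $L^1$ mass of $f$, remove that part of $f$, and repeat. After at most $1/\mu_1$ steps we are left with a function $f'$ that has mass at most $\mu_1$ on every thin set. The removed parts have disjoint supports, so Cauchy--Schwarz gives
\[
\|T_u(f-f')\|_2\ll(R^r\delta_1/\mu_1)^{1/2}\|f\|_2=(R^r\mu_1)^{1/2}\|f\|_2.
\]
Thus $T_u(f-f')$ is negligible.

\emph{Step 2: selecting flats.} Apply the same procedure to $f'$, using the sets $\cN_{2\delta}(F)$ and the threshold $\mu_2$. We obtain flats $F_1,\dots,F_m$ with $m\le1/\mu_2$, and a decomposition $f'=f_0+f_1+\dots+f_m$ into functions with disjoint supports. For $i\ge1$, $f_i$ is supported in $\cN_{2\delta}(F_i)$, while $f_0$ has mass at most $\mu_2$ on $\cN_{2\delta}(F)$ for every flat $F$. Lemma \ref{spread}, with $\Omega=S$ and $\mu=\mu_2$, shows that $T_uf_0$ is negligible.

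\emph{Step 3: points far from a selected flat.} Let $i\ge1$ and $\Omega_i=\cB\setminus\cN_3(F_i)$. A flat $F$ with $\dist(F,\Omega_i)\le1$ contains a point that is within distance $2$ of $\cB$ and at distance at least $1$ from $F_i$. By Lemma \ref{geometry}(b) and $\Lambda^C\delta\le\delta_1$, the set $\cD\cap\cN_{2\delta}(F)\cap\cN_{2\delta}(F_i)$ is thin. Hence $f_i$ has mass at most $\mu_1$ on $\cN_{2\delta}(F)$.

Lemma \ref{spread} therefore applies to $f_i$ with $\Omega=\Omega_i$ and $\mu=\mu_1$. Summing over $i$, we see that $\sum_{i\ge1}1_{\Omega_i}T_uf_i$ is the sum of a function with $L^\infty$ norm at most $\mu_2^{-1}\mu_1^{1/4}t^{d/2}$ and a function with $L^2$ norm $\ll\mu_2^{-1}\mu_1^{1/(2n)}R^r\|f\|_2$. Since $\mu_1^{1/4}\le\mu_1^{1/(2n)}=\mu_2^4$, it is negligible.

\emph{Step 4: points near a selected flat.} It remains to consider $\sum_{i\ge1}1_{\cB\cap\cN_3(F_i)}T_uf_i$. As $F_i$ is isometric to $\R^r$, the set $\cB\cap\cN_3(F_i)$ is covered by $O(R^r)$ unit balls. It therefore contains $O(R^r)$ points of any $\Gamma$-orbit. Since $\|T_uf_i\|_\infty\ll\|u\|_\infty\|f_i\|_1$, the periodisation is bounded by
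\[
O\Big(R^r\|u\|_\infty\sum_i\|f_i\|_1\Big)=O(R^r\|u\|_\infty).
\]
This completes the proof. \qed

\section{Bounds for spherical functions at large distances}\label{phibounds}

\subsection{The differential system}

Let $s_\alpha\in W$ be the reflection in $\alpha$. We use the following theorem of Opdam \cite[Theorem 3.15]{Op}, for the root system $2\Sigma$ with multiplicities $m_\alpha/2$. There is a tube about $\ga$ in $\ga_\C$ such that, for every $\ell\in\ga^*_\C$, there is a holomorphic function $\cG_\ell$ on the tube with $\cG_\ell(0)=1$ and
\[
\partial_\xi\cG_\ell(H)+\sum_{\alpha\in\Sigma^+}m_\alpha\alpha(\xi)\frac{\cG_\ell(H)-\cG_\ell(s_\alpha H)}{1-e^{-2\alpha(H)}}=(\ell+\rho)(\xi)\,\cG_\ell(H)\qquad(\xi\in\ga).
\]
The average of $\cG_\ell$ over $W$ is the Heckman--Opdam hypergeometric function, which for $\ell=i\nu$ equals $\varphi_\nu(\exp H)$; see \cite[Part I, \S5.2]{HeS}.

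Put $\Phi_w(H)=\cG_{i\nu}(w^{-1}H)$, and let $\Phi=(\Phi_w)$, a function with values in $\C^W$. We use the identity $2(1-e^{-2x})^{-1}=\coth x+1$, and note that $\frac12\sum_{\alpha\in w\Sigma^+}m_\alpha\alpha=w\rho$. The equation becomes
\begin{equation}\label{ode}
\partial_\xi\Phi_w=iw\nu(\xi)\Phi_w+\sum_{\alpha\in\Sigma^+}\frac{m_\alpha}2\alpha(\xi)\Big(\coth\alpha(H)\,(\Phi_{s_\alpha w}-\Phi_w)+\sgn(w^{-1}\alpha)\,\Phi_{s_\alpha w}\Big),
\end{equation}
where $\sgn$ is $\pm1$ on $\pm\Sigma^+$. In the open chamber, $\Psi=J^{1/2}\Phi$ therefore satisfies
\begin{equation}\label{ode2}
\partial_\xi\Psi_w=iw\nu(\xi)\Psi_w+\sum_{\alpha\in\Sigma^+}\alpha(\xi)\,b_{\alpha,w}\Psi_{s_\alpha w},\qquad b_{\alpha,w}=\frac{m_\alpha}2\big(\coth\alpha(H)+\sgn(w^{-1}\alpha)\big).
\end{equation}

\subsection{Proof of Theorem \ref{phithm}}

Write $Q=Q(\nu)$, and define $a_w=|W|^{-1}e^{-iw\nu}\Phi_w$. By \eqref{ode}, we have $|\nabla a_w|\ll(1+s(H)^{-1})|\Phi|$. It thus suffices to prove
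\begin{equation}\label{goal}
|\Phi(H)|\ll Q^C\Theta(H)\qquad(H\in\ga^+,\ |H|\le\log t).
\end{equation}

Along a ray from the origin into the open chamber, the first term of \eqref{ode} is skew-Hermitian, the terms involving $\coth$ are negative semidefinite, and the remaining terms are bounded. Hence
\begin{equation}\label{crude}
|\Phi(H)|\ll e^{C|H|}.
\end{equation}
As $\Theta(H)\ge t^{-C}$, this proves \eqref{goal} when $t$ is bounded or $Q\ge t^{1/4}$. Assume from now on that $t$ is large and $Q\le t^{1/4}$. Let $H_0\in\ga^+$ be the vector on which all simple roots equal $1$. Put $s_0=C_0Q/t$, with $C_0$ a large constant, and $s_1=1/(Qt)$. All points considered below have $|H|\ll\log t$.

\emph{Step 1: $s(H)\ge s_0$.} Let $\alpha^\vee=2\alpha/|\alpha|^2$, and define
\[
\widetilde\Psi_w=\Psi_w+\sum_{\alpha\in\Sigma^+}\frac{b_{\alpha,w}}{i\langle w\nu,\alpha^\vee\rangle}\Psi_{s_\alpha w}.
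\]
The coefficients in the sum are $O((Q/t)(1+s(H)^{-1}))$, so $|\widetilde\Psi|\asymp|\Psi|$ in this region if $C_0$ is large. We have
\[
(s_\alpha w\nu-w\nu)(\xi)=-\langle w\nu,\alpha^\vee\rangle\,\alpha(\xi).
\]
When we differentiate $\widetilde\Psi_w$, this identity cancels the sum in \eqref{ode2}. The terms that remain involve a derivative of some $b_{\alpha,w}$ or a product of two of them, and we get
\[
\partial_\xi\widetilde\Psi_w=iw\nu(\xi)\widetilde\Psi_w+O\big((Q/t)(1+s(H)^{-2})\,|\xi|\,|\widetilde\Psi|\big).
\]
The first term does not change $|\widetilde\Psi|$. Join $s_0H_0$ to $H$ by the polygonal path with vertices $s_0H_0$, $H_0$, $H+H_0$, $H$. On the middle segment $s\ge1$, and on the last segment $s(H+xH_0)\ge s_0+x$. The integral of $(Q/t)(1+s^{-2})$ along the path is therefore $\ll(Q/t)(\log t+s_0^{-1})\ll1$. Gronwall's inequality and \eqref{crude} give
\[
|\Psi(H)|\ll|\Psi(s_0H_0)|\ll(Q/t)^{d/2}.
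\]

\emph{Step 2: $s(H)\ge s_1$.} By \eqref{ode2}, the derivative of $|\Psi(H+xH_0)|^2$ for $0\le x\le s_0$ is $O((s_1+x)^{-1}|\Psi|^2)$. Step 1 applies at $x=s_0$, so
\begin{equation}\label{step2}
|\Psi(H)|\ll(s_0/s_1)^C(Q/t)^{d/2}\ll Q^{C'}t^{-d/2}.
\end{equation}

\emph{Step 3: arbitrary $H\in\ga^+$.} Choose $\varrho\in[s_1,Cs_1]$ that differs by at least $s_1$ from each of the numbers $\alpha(H)/\alpha(H_0)$. On the circle $|z|=\varrho$ in $\C$, we have $|\alpha(H+zH_0)|\ge s_1$ for all $\alpha$. Since also $|\nu|\le1/s_1$, all the coefficients of \eqref{ode} are $O(1/s_1)$ on this circle, whose length is $O(s_1)$. The maximum principle, Gronwall's inequality along the circle, and \eqref{step2} now give
\[
|\Phi(H)|\le\max_{|z|=\varrho}|\Phi(H+zH_0)|\ll|\Phi(H+\varrho H_0)|\ll Q^{C'}\prod_{\alpha\in\Sigma^+}\big(t\sinh(\alpha(H)+s_1)\big)^{-m_\alpha/2}.
\]
Finally, $t\sinh(x+s_1)\ge Q^{-1}(1+t\sinh x)$ for $x\ge0$. This proves \eqref{goal}. \qed

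\section{The endpoint bound in compact type}\label{compact}

We finish by proving Theorem \ref{main}(b). After lifting $\psi$, we may assume that $X=S=G_c/K$ is simply connected, and we give it volume $1$. Realise $G_c$ and its noncompact dual inside their common complexification. We use the following facts from \cite[Ch.~V, \S4]{He1}.

The joint eigenspaces are indexed by the spherical highest weights $\mu$. The projection $\Pi_\mu$ onto an eigenspace is convolution with $d_\mu\varphi_\mu$, where $d_\mu$ is its dimension and $\varphi_\mu$ is its spherical function, which is positive definite. The function $\varphi_\mu$ extends holomorphically to the complex group, and restricts to a spherical function on the noncompact dual. Consequently
\[
\varphi_\mu(\exp iH)=|W|^{-1}\sum_{w\in W}\cG_\nu(iw^{-1}H),\qquad\nu=\mu+\rho,
\]
for small $H\in\ga$. We take $\nu$ as the spectral parameter; using $\mu$, as in \cite{Ma}, only requires enlarging $B^*$ slightly. The Weyl dimension formula gives $d_\mu\ll|\nu|^d$.

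Fix a small radius $R_0>0$. We now write $u(H)=u(\exp iH)$ for radial functions, and $J=\prod(\sin\alpha)^{m_\alpha}$. The functions $\Phi_w(H)=\cG_\nu(iw^{-1}H)$ satisfy \eqref{ode} with $\coth$ replaced by $\cot$ and $\sgn$ replaced by $i\sgn$. In \S\ref{phibounds} we used only that the $\sgn$ terms are bounded constants. The same argument, with the path in Step 1 passing through $R_0H_0$ and $H+R_0H_0$, therefore gives
\[
|\varphi_\mu(H)|\ll Q(\nu)^C\Theta(H)\qquad(H\in\ga^+,\ |H|\le R_0).
\]
For bounded $Q(\nu)$ this is \cite[Theorem 1.6]{Ma}.

Lemmas \ref{chi} and \ref{L2} now hold with the same proofs, if we restrict $H$ to $|H|\le R_0$, let $\cS$ be the set of all $\mu+\rho$, and use the Peter--Weyl theorem for inversion. On this ball $J\asymp J_0$, and \eqref{ThetaJ} and \eqref{sub1} remain valid. These are the only inputs to Proposition \ref{local}, which therefore holds for dominated functions supported in $|H|\le R_0/3$.

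Let $b_0\ge0$ be a fixed smooth radial function of integral $1$ supported in $|H|\le R_0/6$, and let $b=b_0*b_0^*$. Let $\mu$ be the weight of $\psi$, and put $k=d_\mu b\varphi_\mu$. This function is dominated and supported in $|H|\le R_0/3$. The spherical coefficients of $b$ are nonnegative and its constant term is $1$, so $b-1$ is positive definite. By the Schur product theorem, $k-d_\mu\varphi_\mu=d_\mu(b-1)\varphi_\mu$ is positive definite too. As $\widehat\chi\ge0$ and $\widehat\chi(\nu)\gg1$, we conclude that
\[
\|\Pi_\mu f\|_2^2\ll\langle T_kf,f\rangle\ll t^{2\sigma(p)}\|f\|_{p'}^2\qquad(2\le p\le\infty).
\]
Theorem \ref{main}(b) follows by duality. \qed

\end{document}
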